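\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newlist{enumalpha}{enumerate}{1}
\setlist[enumalpha,1]{label=(\alph*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\inv}{inv}
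\DeclareMathOperator{\lastjump}{lstjmp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fix}{fix}

\title{Counting wild extensions with tame commutator subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group whose commutator subgroup has order prime to $p$. For all sufficiently large powers $q$ of $p$, we prove an asymptotic formula for the number of $G$-extensions of $\F_q(T)$, ordered by discriminant or by conductor. The exponents are explicit, the error term saves a power, and no restriction is placed on the ramification. This establishes a wild form of Malle's conjecture for a class of groups that contains both the abelian groups and the groups of order prime to $p$.

The main step is a vanishing theorem for the cohomology of wild Hurwitz spaces, which takes the place of homological stability.
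\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G\neq1$ be a finite group and let $K=\F_q(T)$ have characteristic $p$. Malle's conjecture predicts that the number of $G$-extensions of $K$ with discriminant of degree at most $n$ has order of magnitude $n^{b-1}q^{an}$. When $p$ divides $|G|$, the exponents have to account for the fact that wild ramification has moduli. (See Darda and Yasuda \cite{DY} for a general framework.) Asymptotics are known for the following families of groups:
\begin{itemize}
\item Abelian groups of order prime to $p$. (See Wright \cite{Wri}.)
\item Arbitrary groups of order prime to $p$, for large $q$. (See Landesman and Levy \cite{LL} and Santens \cite{San}, who build on Ellenberg, Venkatesh and Westerland \cite{EVW}.)
\item Abelian $p$-groups, for various orderings. (See Lagemann \cite{Lag}, Potthast \cite{Pot} and Gundlach \cite{Gun,Gun2}.)
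\item Certain $p$-groups of nilpotency class two, ordered by last jump. (See Gundlach and Seguin \cite{GS,GS2}.)
\end{itemize}
Non-abelian groups that allow both tame and wild ramification fall outside these families. For some of them, Kl\"uners and M\"uller \cite{KM} and Seguin \cite{Seg} have counted extensions of local fields. The global problem is harder. Class field theory does not describe the extensions, and the method used for tame groups compares Hurwitz spaces with their complex counterparts, whereas wild covers need not lift to characteristic zero.

In this paper, we treat all groups with $p\nmid|[G,G]|$. To each type $\tau$ of local ramification, we attach its number of parameters $d(\tau)$ and its contribution $h(\tau)$ to the invariant by which we count. Let $a$ be the maximum of $d(\tau)/h(\tau)$, and let $b$ be the number of Frobenius orbits of types attaining it. (See Definition~\ref{def:type} and Lemma~\ref{lem:dominant}.)

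\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro}
Assume that $p\nmid|[G,G]|$. Order $G$-extensions by the degree of the conductor, of the discriminant in a faithful permutation representation, or by any other invariant as in Definition~\ref{def:inv}. There are $q_0$ and $\delta>0$ such that, for every power $q\geq q_0$ of $p$, the number of regular $G$-extensions of $\F_q(T)$ with invariant $n$ is
\[
\Pi(n)\,q^{an}+O\big(q^{(a-\delta)n}\big),
\]
where $\Pi$ is a quasi-polynomial of degree exactly $b-1$.
\end{theorem}

The theorem covers, for example, every group with cyclic Sylow $2$-subgroups in characteristic $2$, the group $A_4$ in characteristic $3$, and non-solvable groups such as $\mathrm{P\Gamma L}_2(32)$ in characteristic $5$. (See Examples~\ref{ex:disc} and~\ref{ex:asc}.) We also continue the generating functions for all \'etale $G$-extensions, and for all field extensions, past the circle $|X|=q^{-a}$. We do not evaluate the leading coefficient of $\Pi$, and the method says nothing about small $q$ or about groups with $p\mid|[G,G]|$.

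The proof starts from a parameter space suggested by Gundlach's Artin--Schreier conductor \cite{Gun}. It consists of divisors $D$ on $\PP^1$ together with Witt vectors whose poles are bounded by $D$. A point of $D$ at which the pole could be removed is called a base point. We show that the cohomology of the Hurwitz space relative to the locus of base points vanishes in a linear range (Theorem~\ref{thm:vanishing}). A Lefschetz theorem lets us impose base points at many fixed positions, formal patching makes these positions independent, and each position raises the cohomological degree by one. The last assertion depends on a degeneration that exists only in characteristic $p$: we pull covers back along $T^{p^j}+\varepsilon T$ and let $\varepsilon$ tend to $0$. A sieve then turns the vanishing into an approximate recurrence for the number of extensions.

Combining a range of cohomological vanishing with exponential bounds on Betti numbers is the strategy of \cite{EVW}. Sawin \cite{Saw} used perverse sheaves and Katz's Betti bounds in this way for other counting problems. Our patching arguments follow Harbater \cite{Har} and Katz--Gabber \cite{KatG}, and Lemma~\ref{lem:tame} is the pigeonhole argument of Conway and Parker (see \cite[Appendix]{FV}).

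\section{Definitions}

Throughout, $p\nmid|[G,G]|$. Equivalently, there is a surjection $\pi:G\to P$ onto an abelian $p$-group whose kernel $N$ has order prime to $p$.

\subsection{$G$-extensions}

Let $\Gamma$ be the absolute Galois group of $K$ and $\Gamma^\geo$ that of $\overline\F_q(T)$. We count $G$-extensions as continuous homomorphisms $\varphi:\Gamma\to G$. We call $\varphi$ \emph{regular} if $\varphi(\Gamma^\geo)=G$. Each isomorphism class of regular extensions is thereby counted $|G/Z(G)|$ times.

For a place $v$, let $Q_v=q^{\deg v}$, let $\Gamma_v\supseteq I_v\supseteq I_v^k$ be the decomposition, inertia and upper ramification groups, and let $U_v^k$ be the higher unit groups. The group $\varphi(I_v)$ is the direct product of its normal Sylow $p$-subgroup, which embeds in $P$, and the cyclic group $\varphi(I_v)\cap N$. In particular, it is abelian and all jumps are integers. We denote the last jump by $\lastjump_v(\varphi)$, which is $0$ if $\varphi$ is at most tamely ramified.

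\subsection{Invariants}

\begin{definition}\label{def:inv}
Let $\omega_0,\omega$ be conjugation-invariant functions from abelian subgroups of $G$ to $\Z_{\geq0}$, vanishing on the trivial group. Assume that $\omega_0(C)>0$ if $1\neq C\subseteq N$, and that
\[
0<\omega(A)\leq\omega(B),\qquad \omega_0(A)\leq\omega(A)
\]
for all $p$-subgroups $1\neq A\subseteq B$. The associated \emph{invariant} is
\[
\inv(\varphi):=\sum_v\deg v\cdot\Big(\omega_0(\varphi(I_v))+\sum_{k\geq1}\omega(\varphi(I_v^k))\Big).
\]
\end{definition}

Taking $\omega_0=\omega=1$ on non-trivial groups gives the degree of the conductor. If $V$ is a faithful complex representation, then $\omega_0(H)=\omega(H)=\operatorname{codim}V^H$ gives the degree of its Artin conductor. This includes all discriminants.

A \emph{chain} is a sequence $A_1\supseteq A_2\supseteq\cdots$ of $p$-subgroups of $G$, eventually trivial, with $A_k^p\subseteq A_{pk}$. It is \emph{reduced} if each $A_k$ is generated by the groups $A_i^{p^j}$ with $p\nmid i$ and $ip^j\geq k$. Every chain contains a unique reduced chain with the same terms $A_i$ for $p\nmid i$.

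\begin{definition}\label{def:type}
A \emph{type} is a conjugacy class of pairs $\tau=(A_\bullet,g)$, where $A_\bullet$ is a reduced chain, $g\in N$ centralizes $A_1$, and $A_1\times\langle g\rangle\neq1$. We put
\[
d(\tau):=1+\sum_{p\nmid i}\log_p|A_i|,\qquad
h(\tau):=\omega_0(A_1\times\langle g\rangle)+\sum_{k\geq1}\omega(A_k),\qquad
a:=\sup_\tau\frac{d(\tau)}{h(\tau)}.
\]
A type is \emph{dominant} if $d(\tau)=a\,h(\tau)$. Frobenius acts on types by $g\mapsto g^q$, and $b$ is the number of orbits of dominant types.
\end{definition}

If $\varphi$ is ramified at $v$, the groups $\varphi(I_v^k)$ and the image of a fixed generator of tame inertia determine a Frobenius orbit of types, which we call the type of $\varphi$ at $v$.

\subsection{Generating functions}

We let $F(X):=\sum_\varphi X^{\inv(\varphi)}$. Restricting the sum to surjective or to regular $\varphi$ gives $F^{\mathrm{field}}(X)$ and $F^\reg(X)$, respectively.

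\section{Class field theory}

We identify the restriction to $I_v$ of a homomorphism $\Gamma_v\to P$ with a homomorphism $\chi:U_v^1\to P$. By \cite[Lemma~4.1]{Gun}, if $Q_v=p^f$, then
\begin{equation}\label{eq:units}
U_v^1\cong\prod_{p\nmid i}\Z_p^f,\qquad U_v^k\cong\prod_{p\nmid i}p^{j(i,k)}\Z_p^f,
\end{equation}
where $j(i,k)$ is the least $j\geq0$ with $ip^j\geq k$. In particular, the images of the $U^k_v$ always form a reduced chain.

\begin{lemma}[Local characters]\label{lem:local}
Let $\tau=(A_\bullet,g)$ be a type, and identify $A_1$ with its image in $P$. Let $\Xi_v$ be the group of $\chi:U_v^1\to A_1$ with $\chi(U_v^k)\subseteq A_k$ for all $k$.
\begin{enumalpha}
\item We have $|\Xi_v|=Q_v^{d(\tau)-1}$. A proportion $1-O_\tau(Q_v^{-1})$ of its elements is \emph{exact}, meaning that $\chi(U_v^k)=A_k$ for all $k$.
\item There are a product $\cW$ of groups of truncated Witt vectors, a homomorphism $\cW(\F_p)\to A_1$, and positive weights $m_\alpha$ on the coordinates of $\cW$ making the group law homogeneous, with the following property. Let $\chi_w$ be the $A_1$-torsor induced by the Artin--Schreier--Witt torsor of $w$. Then $w\mapsto\chi_w|_{I_v}$ maps the group $\{w\in\cW(K_v):\operatorname{ord}_v w_\alpha\geq-m_\alpha\}$ onto $\Xi_v$, for every $v$.
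\end{enumalpha}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:units}, $\Xi_v=\prod_{p\nmid i}\Hom(\Z_p^f,A_i)$. An element is exact if all its components are surjective.

(b) For each $i$ prime to $p$ and each $\gamma\in A_i$ of order $p^s>1$, take a factor $W_s$ with weights $i,ip,\dots,ip^{s-1}$, and send $1\in W_s(\F_p)$ to $\gamma$. The Witt vectors with these pole orders give exactly the $\Z/p^s$-valued characters with last jump at most $ip^{s-1}$ \cite{Bry}. Since $(U_v^k)^p\subseteq U_v^{pk}$, such a character maps $U_v^k$ into $p^{j(i,k)}\Z/p^s$, so it yields an element of $\Xi_v$. Conversely, these characters include all those supported on the $i$-th factor of \eqref{eq:units}.
\end{proof}

\begin{lemma}[Dominant types]\label{lem:dominant}
The set of dominant types is finite and non-empty. There is a number $a'$ with $0<a'<a$ such that $d(\tau)\leq a'h(\tau)$ for all other types, and $d(\tau)-1\leq a'h(\tau)$ for all types.
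\end{lemma}
\begin{proof}
There are finitely many types with bounded $h$, and finitely many in total if $P=1$. It therefore suffices, for $P\neq1$, to find $\alpha$ such that $d\leq\alpha h+O(1)$ for all types and $d>\alpha h$ for one type.

Fix $p$-subgroups $B_1\supsetneq\dots\supsetneq B_s\supsetneq B_{s+1}=1$. A chain with terms among these is described by the numbers $v_j=|\{k:A_k\supseteq B_j\}|$. These are subject to $0\leq v_1\leq\dots\leq v_s$, and to $v_{j'}\geq pv_j$ whenever $B_j^p\neq1$ and $j'$ is the largest index with $B_j^p\subseteq B_{j'}$. The inequalities define a rational polyhedral cone. With $l_j=\log_p[B_j:B_{j+1}]$ and $o_j=\omega(B_j)-\omega(B_{j+1})$, we have
\[
d=1+\sum_jl_j\big(v_j-\lfloor v_j/p\rfloor\big),\qquad \sum_k\omega(A_k)=\sum_jo_jv_j.
\]
Let $\alpha$ be the maximum of $(1-\frac1p)\sum l_jv_j/\sum o_jv_j$ on these finitely many cones. Then $d\leq\alpha h+O(1)$. The maximum is attained at a point $(c_j)$ with coordinates in $p\Z$. The point $v_j=\max(c_j-1,0)$ lies in the same cone. Reducing the corresponding chain and taking $g=1$ gives a type with $d=1+(1-\frac1p)\sum l_jc_j$ and $h\leq\sum o_jc_j$.
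\end{proof}

\section{Hurwitz spaces}\label{sn:hurwitz}

In Sections~\ref{sn:hurwitz}--\ref{sn:sieve}, we fix a type $\tau=(A_\bullet,g)$. Put $d=d(\tau)$ and $A=\pi(A_1)$, let $e$ be the order of $g$, and take $\cW$ as in Lemma~\ref{lem:local}. Let $m=\sum m_\alpha$ and $m'=\dim\cW$. Let $\Lambda$ be a set of injective homomorphisms $\lambda:A\times\mu_e\to G$ for which $\pi\lambda$ is the projection to $A$. We assume that $\Lambda$ is stable under conjugation and under Frobenius, which acts through $\mu_e$. The constructions will also be applied to subgroups of $G$.

\subsection{Covers}

Let $\cT_n$ be the variety of pairs $t=(D,w)$, where $D$ is an effective divisor of degree $n$ on $\PP^1$ and $w$ is a rational map to $\cW$ \emph{bounded by $D$}, meaning that $w_\alpha\in H^0(\cO(m_\alpha D))$. It is a vector bundle over $\PP^n$, of dimension $(m+1)n+m'$. Writing $D=\{f=0\}$ and $w_\alpha=g_\alpha/f^{m_\alpha}$ for binary forms $f,g_\alpha$ identifies $\cT_n$ with the open set $f\neq0$ in a weighted projective space $\overline\cT_n$. The complement is empty or has codimension $n+1$.

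\emph{Local data} $\varphi_S$ consist of a non-empty finite set $S$ of places and a $G$-torsor $\varphi_v$ over $K_v$ for each $v\in S$. Their \emph{size} is $\|S\|:=\sum_{v\in S}(1+\lastjump\varphi_v)\deg v$.

\begin{definition}
Let $t=(D,w)$ be a geometric point of $\cT_n$ with $D\cap S=\emptyset$. A \emph{$t$-cover} is a $G$-torsor $\cY$ on $\PP^1\setminus(D\cup S)$ with the following structures on punctured formal discs:
\begin{enumalpha}
\item at each point of $S$, a \emph{framing}, that is, an isomorphism with the prescribed torsor;
\item at each $x\in D$, a \emph{label}, that is, a section $\lambda$ of $\cY\times^G\Lambda$ such that inertia acts through $\lambda\circ(\chi_w,\kappa^{\operatorname{mult}_xD})$. Here, $\kappa$ is the tame character with values in $\mu_e$.
\end{enumalpha}
\end{definition}

A label thus identifies $\cY$ near $x$ with the \emph{standard torsor} $\lambda_*(\chi_w,f^{1/e})$, up to conjugation. For generic $t$, labels are determined by $\cY$. By partial fractions, there is geometrically a $P$-torsor $\psi$ on $\PP^1\setminus S$ with local behavior $\pi\varphi_S$, and then $\cY/N\cong\psi+\chi_w$. Since $p\nmid|N|$, there are finitely many $t$-covers, and this set is unchanged by extension of the algebraically closed base field. The framings leave no automorphisms. Hence, the generic covers form a finite \'etale scheme over the function field of $\cT_n$. We let $Z_n$ be the normalization of $\cT_n$ in this scheme.

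\begin{lemma}[Good reduction]\label{lem:good}
Over the open subset of $Z_n$ where $D$ misses some point of $S$, the generic cover extends to a $G$-torsor $\cY$ on $(\PP^1\times Z_n)\setminus(D\cup S)$. On the formal disc at a point of $S\setminus D$, this family is constant.
\end{lemma}
\begin{proof}
Let $s\in S\setminus D$. By the framing at $s$, the generic $P$-quotient differs from $\psi+\chi_w$ by a $P$-torsor that is \'etale over the base. It therefore extends to a $P$-torsor $Y$, which is smooth over $Z_n$. Let $j$ be the inclusion of the generic points of $Z_n$. By smooth base change for groups of order prime to $p$ \cite[XVI.1.2]{SGA4}, the remaining $N$-torsor on the generic fiber of $Y$ defines a section of the pullback of $R^1j_*N$ to $Y$. This section is locally constant on the geometric fibers of $Y\to Z_n$.

Near $s$, pull back along a constant cover of curves that trivializes $\varphi_s$. The torsor then extends across $s$ and is trivial along $s$, by the framing. Our section is thus trivial near $s$. Every component of every fiber of $Y$ approaches $s$, so the section is trivial everywhere. As $Z_n$ is normal, the torsor extends. The pulled back torsor is \'etale on the whole formal disc at $s$, which gives the last claim.
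\end{proof}

We use the following form of \emph{formal patching} (cf.\ \cite{Har,HS}). Let $R$ be a normal complete Noetherian local ring with algebraically closed residue field, and let $\Delta\subset\PP^1_R$ be a relative effective divisor. Giving a $G$-torsor on $\PP^1_R\setminus\Delta$ is equivalent to giving:
\begin{itemize}
\item a $G$-torsor on the special fiber of $\PP^1_R\setminus\Delta$;
\item for each closed point $x\in\Delta$, a $G$-torsor on the \emph{disc} $\Spec\widehat\cO_{\PP^1_R,x}\setminus\Delta$;
\item isomorphisms between these on the special fibers of the discs.
\end{itemize}
Indeed, the first torsor lifts uniquely to all infinitesimal thickenings. One glues it to the normalizations of the other torsors and applies Grothendieck's existence theorem.

\begin{lemma}[Moduli of covers]\label{lem:moduli}\leavevmode
\begin{enumalpha}
\item There is an open subscheme $\cH_n\subseteq Z_n$, defined over $\F_q$ and \'etale over $\cT_n$, whose geometric points are the isomorphism classes of $t$-covers.
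\item A family of covers over a normal variety, given near $D$ by standard torsors and near $S$ by constant ones, defines a morphism to $\cH_n$.
\item For bounded $n+\|S\|$, the maps $\cH_n\to\cT_n$ belong geometrically to finitely many families of finite type over $\F_p$.
\end{enumalpha}
\end{lemma}
\begin{proof}
Given a $t$-cover, patch it over $R=\widehat\cO_{\cT_n,t}$ with the standard torsors at $D$ and the constant torsors at $S$. The generic fiber is a cover, so we get a section $\Spec R\to Z_n$. Since $Z_n$ is normal and finite over $\cT_n$, it is \'etale at the resulting point $z$. The point $z$ determines the generic fiber, hence the whole family with its framings and labels, hence the $t$-cover. The family and its local descriptions descend from $R$ to the strict henselization, and so to an \'etale neighborhood of $z$. The set of all such $z$ is therefore open, proving (a).

By uniqueness in patching, a family as in (b) is pulled back from the one just constructed over each complete local ring of its base. This gives (b).

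For (c), recall that inertia groups are abelian. Each geometric local torsor of bounded last jump is thus induced from a Kummer torsor and a Witt vector with bounded poles. These data and their positions are parametrized by finitely many smooth varieties $\mathcal S$. The construction of $Z_n$ and the proof of (a) apply unchanged over $\cT_n\times\mathcal S$.
\end{proof}

\subsection{Local models}

We now work over an algebraically closed field. Let $\cT_n^0\subseteq\cT_n$ be the affine space defined by $\infty\notin D$ and $w(\infty)=0$. A \emph{local model} of degree $n$ is a space defined like $Z_n$, with $\cT_n^0$ in place of $\cT_n$, and with local data consisting of a tame torsor at $\infty$. For a local model at a point $x\in S$, we include $\varphi_x$ in the data.

Let $t=(\sum n_xx,w)\in\cT_n$, and choose the coordinate so that $\infty\notin D$. By partial fractions and induction on the length of Witt vectors, the addition map
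\begin{equation}\label{eq:add}
\cW\times\prod_{x\in D}\cT^0_{n_x}\longrightarrow\cT_n
\end{equation}
is \'etale at the point $(w(\infty),(n_xx,w_x)_x)$ above $t$, where $w_x$ is the polar part of $w$ at $x$.

\begin{lemma}[Product structure]\label{lem:product}
Assume that $D$ misses some point of $S$.
\begin{enumalpha}
\item For each $z\in Z_n$ above $t$, there are points $z_x$ of local models $Z_x$ such that \eqref{eq:add} lifts to an isomorphism between the strict localizations of $\cW\times\prod Z_x$ and of $Z_n$. On the disc at $x$, the torsor $\cY$ is pulled back from $Z_x$.
\item Conversely, take a torsor on $\PP^1\setminus(D\cup S)$ framed at $S\setminus D$, points $z_x$ of local models above the $(n_xx,w_x)$, and isomorphisms between the corresponding torsors on the punctured discs. These data come from a point $z$ as in (a).
\end{enumalpha}
\end{lemma}
\begin{proof}
For (b), let $R'$ be the completed local ring of $\cW\times\prod Z_x$. It is normal. Patch the given torsor with the discs of the universal torsors of the $Z_x$, and with constant discs at $S\setminus D$. On the disc at $x$, the torsors $\chi_w$ and $\chi_{w_x}$ are isomorphic, so the generic fiber is a cover. By normality, we get a map $\Spec R'\to Z_n$.

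For (a), let $R=\widehat\cO_{Z_n,z}$. The inertia group of $\cY_z$ at $x$ is abelian. Using a polar part and a Kummer torsor, we can therefore extend the local torsor at $x$ to a torsor on $\PP^1\setminus\{x,\infty\}$ that is tame at $\infty$. Choose a framing at $\infty$, and patch this torsor over $R$ with the disc of $\cY$ at $x$. The generic fiber defines a map $\Spec R\to Z_x$ to a local model. Together, these give a map $\Spec R\to\Spec R'$. This map and the one from (b) are mutually inverse, because both composites leave all patching data unchanged. The isomorphism descends to strict localizations, as both sides are normal and are finite and generically \'etale over the same excellent henselian ring.
\end{proof}

The isomorphism matches $\cH_n$ with the product of the corresponding open sets $\cH_x\subseteq Z_x$. Lemmas~\ref{lem:good}--\ref{lem:product} also hold for local models in place of $Z_n$, with the factor $\cW$ omitted.

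\section{Base points}

A \emph{base point} of $(D,w)\in\cT_n$ is a point $x$ such that $D-ex$ is effective and $w$ is bounded by $D-ex$. For a local model $Z$ with open set $\cH$, let $Z^{\mathrm{bp}}$ be the closure of the set of points of $\cH$ that have a base point. We first show that $Z^{\mathrm{bp}}$ contains all sufficiently degenerate points of $Z$.

\begin{lemma}[Tame collisions]\label{lem:tame}
Consider an $N$-torsor on $\A^1\setminus\{x_1,\dots,x_n\}$, where the $x_i$ are generic and $n\geq|N|^2$. It has a specialization in which exactly $|N|$ of the $x_i$ coincide, the configuration is otherwise generic, and the torsor is unramified at the point of collision.
\end{lemma}
\begin{proof}
Add a framing at an unramified point. The Hurwitz scheme of such torsors is finite \'etale over the ordered configuration space over the Witt vectors of the base field. The components of its geometric generic and special fibers correspond, since the configuration space has a compactification with relative normal crossings. (See \cite[XIII]{SGA1} and \cite[Section~7]{EVW}.)

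Over $\mathbb C$, some element occurs $|N|$ times in the monodromy tuple, and braid moves bring these entries next to each other. Their product is $1$, so letting the corresponding points collide gives a boundary point as required. Specialize this point to characteristic $p$ in the normalization of $\A^n$ in our component of the Hurwitz scheme. The torsor extends there by the proof of Lemma~\ref{lem:good}, and remains unramified at the collision because it is tame. By going-down, the resulting point is a specialization of the given generic point.
\end{proof}

\begin{lemma}[Existence of base points]\label{lem:bp}
There is a number $n_0$, depending only on $G$ and $\tau$, with the following property. Let $Z$ be a local model with data only at $\infty$, and let $z\in Z$ lie above $(nx,w)$, where $n\geq n_0$ and $w$ is bounded by $(n-n_0)x$. Then $z\in Z^{\mathrm{bp}}$.
\end{lemma}
\begin{proof}
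By Lemma~\ref{lem:product}, a point lies in $Z^{\mathrm{bp}}$ as soon as one of its local factors has this property. By going-down, $z$ is a specialization of a point above a generic pair $(n_0x+D',w')$ with $w'$ bounded by $D'$. Passing to the factor at $x$, we may assume that $n=n_0$ and $w=0$.

Scaling the coordinate around $x$ by $|N|$-th powers defines an action of $\mathbb G_m$ on $Z$, with positive weights on $\cT_n^0$. Each component of $Z$ is therefore a cone. It has a unique point above $(nx,0)$, its \emph{vertex}, which lies in the closure of every orbit. Since $Z^{\mathrm{bp}}$ is stable, it suffices to show that each component $C$ of $Z$ meets $Z^{\mathrm{bp}}$. Note that distinct components are disjoint, as $Z$ is normal.

\emph{Step 1: Insertions.}
Let $\beta$ be a component of a local model with trivial torsor at $\infty$. The torsor at its vertex is trivial. Given data as in Lemma~\ref{lem:product}(b) and a point $y$ of the torsor away from $D\cup S$, we can thus \emph{insert} the vertex of $\beta$ below $y$, matching its framed sheet with $y$. Translating the vertex within its local factor shows that the insertion at a generic point specializes to the insertion at $y$. The component obtained by several insertions therefore depends only on the connected components of the torsor on which we insert.

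Let $\beta^r$ be the component obtained by inserting $\beta$ at $r$ points of the framed sheet of the trivial torsor. The vertex of $\beta^r$ is a specialization of these points. Hence, inserting $\beta^r$ once gives the same component as inserting $\beta$ at $r$ points of the same connected component.

\emph{Step 2: Pigeonhole.}
Fix a power $r=p^j>e$. Let $s$ be the number of components of the local model of degree $|N|$ with trivial torsor at $\infty$, and take $n_0\geq|N|^2+(s+1)r|N|$. The component $C$ has a point above $(D,0)$ with $D$ generic. Since $w=0$, its torsor is induced from an $N$-torsor. Applying Lemma~\ref{lem:tame} repeatedly, we find a point of $C$ with $w=0$ whose divisor has $(s+1)r$ points of multiplicity $|N|$ at which the torsor is unramified. Choose points above them on one connected component of the torsor. By Lemma~\ref{lem:product}(a), our point is obtained by insertions at these points, and some component $\beta$ is inserted $r$ times. By Step~1, $C$ has a point with the vertex of $\beta^r$ as a local factor. It remains to prove that $\beta^r$ contains a point of $\cH$ with a base point.

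\emph{Step 3: Degeneration to Frobenius.}
Take a cover in $\beta\cap\cH$, above $(D,w)$, and pull it back along
\[
h_\varepsilon(T)=T^r+\varepsilon T\qquad(\varepsilon\in\A^1).
\]
Standard torsors pull back to standard torsors, and the pullback is unramified and framed at $\infty$. By Lemma~\ref{lem:moduli}(b), these covers lie in one component. This component is $\beta^r$. To see this, take $\varepsilon$ generic and let the original cover tend to the vertex of $\beta$ at $0$. The limit is the trivial torsor with an insertion at each of the $r$ roots of $h_\varepsilon$. Up to translation and scaling, the inserted disc is that of $\beta$, transformed by the coordinate change $T\mapsto T+cT^r$ with $c$ generic. The construction in Lemma~\ref{lem:product}(a), applied with $c$ as an extra formal parameter, assigns to this disc the same component as for $c=0$, namely $\beta$.

For $\varepsilon=0$, we obtain a cover above $(rD',\sigma^jw')$. Here, $\sigma$ is the Frobenius of $\cW$, and $(D',w')$ arises from $(D,w)$ by taking $r$-th roots of the coefficients. Using Teichm\"uller multiples, put
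\[
w_c:=w'+(\sigma^j-1)([c]w')\qquad(c\in\A^1).
\]
All $w_c$ are bounded by $rD'$ and the family $\chi_{w_c}$ is constant. Keeping the torsor and the labels fixed, we get a family of covers above $(rD',w_c)$. It joins the previous cover, at $c=1$, to a cover above $(rD',w')$. Since $r-1\geq e$, every point of $D'$ is a base point of the latter.
\end{proof}

Fix a prime $\ell\neq p$. Cohomology is taken over $\overline\F_q$.

\begin{lemma}[Lefschetz theorem]\label{lem:lefschetz}
Let $U$ be open in a projective variety $\overline U$, and let $\cK\in{}^pD^{\geq s}(U)$. Assume that the closure of the support of $\cK$ meets $\overline U\setminus U$ in dimension at most $s'$, where $s'\geq0$. If $B$ is an intersection of $j$ ample divisors, then $H^i(U,U\cap B;\cK)=0$ for $i<s-s'-j$.
\end{lemma}
\begin{proof}
The derived direct image $\overline\cK$ on $\overline U$ lies in ${}^pD^{\geq s}$. Restriction to a divisor lowers this bound by at most one, and the complement of an ample divisor is affine. Artin vanishing \cite[Section~4.1]{BBD}, applied $j$ times, gives $H^i(\overline U,B;\overline\cK)=0$ for $i\leq s-j$. Since $\overline\cK|_B\in{}^pD^{\geq s-j}$, its cohomology with supports in $B\setminus U$ vanishes in degrees below $s-j-s'$.
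\end{proof}

Let $\cH_n^{\mathrm{bp}}\subseteq\cH_n$ be the closed set of covers having a base point. For $0\leq k\leq n/e$, consider the finite map
\[
(\PP^1)^k\times\cT_{n-ek}\to\cT_n,\qquad (y_1,\dots,y_k,D,w)\mapsto\Big(D+e\sum y_i,\,w\Big).
\]
Its pullback $\cH_n^{(k)}$ to $\cH_n$ is smooth of dimension $d_k=k+(m+1)(n-ek)+m'$. Let $\cK_k$ be the sign-isotypic part, for the symmetric group $S_k$, of the direct image of $\Ql$ under $\cH_n^{(k)}\to\cH_n$. Its stalk at a cover is the $k$-th exterior power of the vector space spanned by the base points. The Koszul complex
\begin{equation}\label{eq:koszul}
\cK_0\to\cK_1\to\cK_2\to\cdots
\end{equation}
therefore resolves the extension by zero $\cK$ of $\Ql$ from $\cH_n\setminus\cH_n^{\mathrm{bp}}$.

\begin{theorem}[Vanishing]\label{thm:vanishing}
For all local data, we have
\[
H^i(\cH_n,\cH_n^{\mathrm{bp}};\Ql)=0\qquad\text{for }i<s:=\left\lfloor\frac{n}{e(n_0(m+1)+1)}\right\rfloor.
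\]
\end{theorem}
\begin{proof}
Let $\rho:\cH_n\to\cT_n$ be the projection. Choose distinct geometric points $x_1,\dots,x_s\notin S$. Let $B\subseteq\overline\cT_n$ be the locus where $f$ vanishes to order $n_0$, and each $g_\alpha$ to order $n_0m_\alpha$, at each of these points. It is defined by $j=sn_0(m+1)$ homogeneous equations.

As $\rho$ is quasi-finite, $R\rho_*\cK_k\in{}^pD^{\geq d_k}$. The closure of its support lies in the image of $(\PP^1)^k\times\overline\cT_{n-ek}$, so it meets the boundary in dimension at most $d_k-(n-ek)$. By Lemma~\ref{lem:lefschetz}, the cohomology of $R\rho_*\cK_k$ relative to $B$ vanishes below degree $n-ek-j$. The term $\cK_k$ sits in degree $k$ of \eqref{eq:koszul}, and $k+n-ek-j\geq n/e-j\geq s$. Thus, the cohomology of $R\rho_*\cK$ relative to $B$ vanishes below degree $s$.

It now suffices to show that the stalk of $R\rho_*\cK$ at any $t\in B\cap\cT_n$ vanishes below degree $s$. Adding to $S$ a point outside $D$, with the trivial torsor, replaces $\cH_n$ near $t$ by a $G$-torsor over it. The old stalk is a direct summand of the new one, so we may assume that Lemma~\ref{lem:product} applies. Having no base point is a condition on each local factor separately. By the K\"unneth formula, the stalk is the direct sum, over the points $z\in Z_n$ above $t$, of
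\[
\bigotimes_{x\in D}R\Gamma\big(V_x,V_x^{\mathrm{bp}};\Ql\big).
\]
Here, $V_x$ is the preimage of $\cH_x$ in the strict localization of $Z_x$ at $z_x$, and $V_x^{\mathrm{bp}}$ is its locus of base points. Each $V_x$ is connected, since $Z_x$ is normal. For $x=x_1,\dots,x_s$, Lemma~\ref{lem:bp} shows that $V_x^{\mathrm{bp}}\neq\emptyset$. These $s$ factors therefore lie in degrees at least $1$.
\end{proof}

From here to the end of Section~\ref{sn:sieve}, the constant in $\ll$ may depend on $G$, $\tau$, $n$ and $\|S\|$, \emph{but not on $q$}. The positive constants $c$ and $C$ depend only on $G$ and $\tau$, and may change from line to line.

\begin{corollary}\label{cor:moebius}
Let $E$ run over the $\F_q$-rational reduced divisors consisting of base points of $z$, and let $\mu$ be the M\"obius function. Then
\[
\sum_{z\in\cH_n(\F_q)}\sum_E\mu(E)\,q^{-d_{\deg E}}\ll q^{C-cn}.
\]
\end{corollary}
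\begin{proof}
The trace of Frobenius on the stalk of $\cK_k$ at $z$ is $(-1)^k\sum_{\deg E=k}\mu(E)$. By the trace formula and Poincar\'e duality on the $\cH_n^{(k)}$, the left-hand side is the alternating trace of the inverse of geometric Frobenius on $H^*(\cH_n,\cK)$. The dimension of this space is $\ll1$ by Lemma~\ref{lem:moduli}(c). We need a lower bound for its weights.

The fiber of $\cH_n^{(k)}\to\cT_{n-ek}$ over $t=(D,w)$ is the disjoint union, over the $t$-covers $\cY$, of the powers $\cC^k$. Here, $\cC$ is the affine curve of possible labels: it is $\cY\times^G\Lambda$, with one point added above each $x\in D$ for the label already present there. The sign part of $H_c^*(\cC^k)$ is
\[
\bigoplus_i{\textstyle\bigwedge^i}H_c^2(\cC)\otimes\operatorname{Sym}^{k-i}H_c^1(\cC).
\]
As $\dim H^2_c(\cC)\leq|\Lambda|$, it lies in degrees at most $k+|\Lambda|$. Hence, $H_c^j(\cH_n,\cK_k)=0$ for $j>2d_k-k+|\Lambda|$. Dually, $H^j(\cH_n,\cK_k)=0$ for $j<k-|\Lambda|$.

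By \eqref{eq:koszul} and Theorem~\ref{thm:vanishing}, every eigenvalue on $H^*(\cH_n,\cK)$ occurs in some $H^j(\cH_n,\cK_k)$ with $j+k\geq s$. This forces $j\geq(s-|\Lambda|)/2$. Since $\cH_n^{(k)}$ is smooth, the eigenvalue has absolute value at least $q^{j/2}$ \cite{Del}.
\end{proof}

\section{Sieving}\label{sn:sieve}

Consider power series in $X$ that depend on $q$ and $\varphi_S$. We call such a family \emph{negligible} if the coefficient of $X^n$ is $\ll q^{C-cn}$, for all $n$ and all local data. We write $\varphi\sim\varphi_S$ if $\varphi$ has the prescribed localizations up to conjugacy.

We repeatedly use two elementary bounds. The number of local homomorphisms with given $\pi\varphi|_{I_v}$ is bounded in terms of $G$. The number of global $\varphi$ with given ramified places and given characters $\pi\varphi|_{I_v}$ is bounded in terms of the size of these data, since prime-to-$p$ fundamental groups of curves have boundedly many generators in terms of the genus and the number of punctures.

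Say that $\varphi$ has \emph{type $\Lambda$} at $v$ if $\varphi|_{I_v}=\lambda\circ(\chi,\kappa)$ with $\lambda\in\Lambda$ and $\chi\in\Xi_v$ exact. Let $\cF$ be the set of $\varphi\sim\varphi_S$ that are unramified or of type $\Lambda$ at each $v\notin S$. Let $n(\varphi)$ be the total degree of the ramified places outside $S$. The group $\Gamma$ acts on $\Lambda$ through $\varphi$ and $\mu_e$, and we let $\fix_v(\varphi)$ be the number of elements fixed by $\Gamma_v$. Finally, put
\[
u:=X^e/q,\qquad E_\varphi^\Lambda(X):=\prod_{\substack{v\notin S\\ \varphi\text{ unramified at }v}}\big(1-\fix_v(\varphi)\,u^{\deg v}\big).
\]

\begin{lemma}\label{lem:sieve}
The series $\sum_{\varphi\in\cF}(X/q^d)^{n(\varphi)}E_\varphi^\Lambda(X)$ is negligible.
\end{lemma}
\begin{proof}
For $k\geq1$, there are $Q_v^{mk}$ polar parts $w$ at $v$ that are bounded by $kv$. Let $W_{v,k}(\varphi)$ be $Q_v^{-(m+1)k}$ times the number of pairs $(w,\lambda)$ in which $w$ is such a polar part, $\lambda\in\Lambda$ is fixed by $\Gamma_v$, and $\varphi|_{I_v}=\lambda\circ(\chi_w,\kappa^k)$. Let $1_{\mathrm{ur}}$ and $1_\Lambda$ indicate that $\varphi$ is unramified, or of type $\Lambda$, at $v$. Define
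\begin{align*}
\Omega_v(\varphi)&:=1_{\mathrm{ur}}\cdot\big(1-\fix_v(\varphi)u^{\deg v}\big)+(1-u^{\deg v})\sum_{k\geq1}W_{v,k}(\varphi)X^{k\deg v},\\
V_v(\varphi)&:=1_{\mathrm{ur}}\cdot\big(1-\fix_v(\varphi)u^{\deg v}\big)+1_\Lambda\cdot Q_v^{-d}X^{\deg v}.
\end{align*}
In Corollary~\ref{cor:moebius}, write the divisor of $z$ as $D+eE$, with $w$ bounded by $D$. Each choice of polar parts comes from $q^{m'}$ vectors $w$. Sorting the sum by $\varphi$, we see that it equals the coefficient of $X^n$ in
\[
\sum_{\varphi\sim\varphi_S}\ \prod_{v\notin S}\Omega_v(\varphi),
\]
multiplied by the factor $|G|^{-1}\prod_{v\in S}|\operatorname{Aut}\varphi_v|$ coming from the framings. This series is therefore negligible. The claim is the same statement for $V_v$.

If $\varphi$ has type $\Lambda$ at $v$, then $\lambda$ is unique, and $W_{v,1}(\varphi)=Q_v^{-d}$ by Lemma~\ref{lem:local}. The remaining values of $W_{v,1}$ add up to $O(Q_v^{-2})$ as the local homomorphism varies, and the values of $W_{v,k}$ add up to $O(Q_v^{-k})$. Thus, the coefficients of $X^{j\deg v}$ in $V_v-\Omega_v$ vanish for $j=0$ and otherwise have total absolute value $O(Q_v^{-\max(2,j/e)})$, which is $O(Q_v^{-1-j/2e})$.

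Expand the product of the $V_v=\Omega_v+(V_v-\Omega_v)$. The terms in which the second summands contribute $X^j$ have total mass $\ll q^{-j/2e}$, summed over the places involved and their local homomorphisms. After adding these to the local data, the remaining sum contributes $\ll q^{C-c(n-j)}$ to the coefficient of $X^n$. Summing over $j$ proves the claim.
\end{proof}

Let $M$ be a common multiple of the numbers $ef$ with $1\leq f\leq|\Lambda|$.

\begin{lemma}[Changing weights]\label{lem:weights}
Let $H\subseteq G$ be a subgroup, and suppose that the series in Lemma~\ref{lem:sieve} is still negligible when restricted to those $\varphi$ with $\varphi(\Gamma^\geo)=H$. Then the restricted series remains negligible if we multiply each term by either of the following series $B_\varphi$:
\begin{enumalpha}
\item $E_\varphi^{\Lambda'}$, for any other set $\Lambda'$ as in Section~\ref{sn:hurwitz};
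\item $(1-X^M)^s/E_\varphi^\Lambda$, if each of these $\varphi$ has at most $s$ orbits on $\Lambda$.
\end{enumalpha}
\end{lemma}
\begin{proof}
The $\Gamma$-set $\Lambda$ defines an \'etale cover $\cC$ of the affine curve obtained by removing $S$ and the ramified places. The product of $E_\varphi^\Lambda$ with the zeta function of $\cC$ at $u$ has Euler factors $1+O(u^{2\deg v})$. By the Riemann hypothesis for $\cC$,
\[
E_\varphi^\Lambda=\Theta\cdot\prod_i(1-X^{ef_i}),
\]
where $f_i\leq|\Lambda|$ are the degrees of the constant fields of the components of $\cC$, and the coefficients of $X^j$ in $\Theta^{\pm1}$ are $\ll q^{-j/2e}$ for $j,n(\varphi)\leq n$. The same holds for $\Lambda'$. In both cases, the coefficient $B_{\varphi,j}$ of $X^j$ in $B_\varphi$ is thus $\ll q^{C-j/2e}$.

Consider the contribution of $B_{\varphi,j}$ to the coefficient of $X^n$. For $j>n/4$, this bound suffices, since the coefficients of the original terms have total absolute value $\ll1$. For $j\leq n/4$, expand the Euler product instead. This writes $B_{\varphi,j}$ as a sum, over effective divisors $\mathfrak m$ of degree at most $j/e$, of $q^{-\deg\mathfrak m}$ times a bounded function of the localizations of $\varphi$ at $\mathfrak m$. The function vanishes unless these localizations are unramified. Add them to the local data. This removes from $E_\varphi^\Lambda$ a polynomial factor of degree at most $j$ with bounded coefficients. By assumption, the remaining sum contributes $\ll q^{C-c(n-2j)}$, and $\sum_{\mathfrak m}q^{-\deg\mathfrak m}\ll1$.
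\end{proof}

\begin{corollary}\label{cor:largeq}
Let $\Lambda$ be the orbit under $G$ and Frobenius that corresponds to $\tau$. The following series are negligible:
\[
(1-X^M)\sum_{\varphi\in\cF\text{ regular}}(X/q^d)^{n(\varphi)},\qquad
(1-X^M)^{|\Lambda|}\sum_{\varphi\in\cF}(X/q^d)^{n(\varphi)}.
\]
\end{corollary}
\begin{proof}
For subgroups $H\trianglelefteq G'\subseteq G$, let $\Lambda_H$ be the set of $\lambda\in\Lambda$ with image in $H$. We show by induction on $|H|$ that the hypothesis of Lemma~\ref{lem:weights} holds for $(G',\Lambda_H,H)$. This is clear if $\Lambda_H=\emptyset$, as the series is then a bounded constant. We may also assume that the inertia groups of the local data lie in $H$, since the sum is otherwise empty.

Apply Lemma~\ref{lem:sieve} to $(G',\Lambda_H)$. Each $\varphi$ in that sum is everywhere unramified modulo $H$, so $H_1:=\varphi(\Gamma^\geo)\subseteq H$. Moreover, $\varphi$ takes values in the normalizer of $H_1$ in $G'$, and
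\[
E_\varphi^{\Lambda_H}=E_\varphi^{\Lambda_{H_1}}\cdot E_\varphi^{\Lambda_H\setminus\Lambda_{H_1}}.
\]
The proof of Lemma~\ref{lem:weights}(a) uses only that $\Lambda'$ is a finite set on which the group and Frobenius act. By induction, the terms with $H_1\neq H$ are therefore negligible, and hence so are those with $H_1=H$.

Now apply Lemma~\ref{lem:weights}(b) with $G'$ the normalizer of $H$ in $G$. For $H=G$, there is one orbit on $\Lambda$, which gives the first claim. Summing over all $H$ gives the second.
\end{proof}

\section{Conductors and discriminants}

So far, we have no control over the dependence of the implied constants on $n$ and $\|S\|$. We now show that it is at most exponential.

Fix a type $\tau$ and a finite set $S\ni\infty$ of places. At each $v\in S$, prescribe a type $\tau_v$ or require $\varphi$ to be unramified. This determines the size $\|S\|$. Put $d_S:=\sum_v(d(\tau_v)-1)\deg v$. Let $R(n)$ be the number of $\varphi$ that satisfy these conditions and whose other ramified places all have type $\tau$ and total degree $n$. We may count either all such $\varphi$ or only the regular ones. If $r\equiv1$ modulo the order of $q$ in $(\Z/|N|)^\times$, then $q$ and $q^r$ have the same orbits on types. For these $r$, let $R_r(n)$ be the corresponding number over $\F_{q^r}(T)$.

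\begin{lemma}[Number of eigenvalues]\label{lem:betti}
As a function of $r$, the number $|\mathrm{GL}_{|G|}(\F_{q^r})|\cdot R_r(n)$ is a sum of at most $C^{n+\|S\|}$ terms $\pm\alpha^r$ with $\alpha\in\mathbb C$. The constant $C$ depends only on $G$ and $\tau$.
\end{lemma}
\begin{proof}
Write $n'=n+\|S\|$. An extension corresponds to a $G$-algebra structure on a vector bundle $\mathcal E=\bigoplus_{i=1}^{|G|}\cO(-a_i)$ on $\PP^1$, whose spectrum is smooth and generically a torsor. We have $a_i\geq0$ and $\sum a_i=O(n')$, so there are polynomially many possible $\mathcal E$. For each one, define an affine variety $V$ by the following data:
\begin{itemize}
\item the coefficients of the multiplication, the unit and the $G$-action, subject to the axioms;
\item a monic polynomial $f$ of degree $n$ such that $f_1:=f\prod_{v\in S\setminus\{\infty\}}v$ is squarefree, together with the inverse of $f_1'$ modulo $f_1$;
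\item a scalar and its inverse, expressing that the determinant over $\A^1$ of the Galois map $\mathcal E\otimes\mathcal E\to\prod_G\mathcal E$ is this scalar times the product of powers of $f$ and of the $v$ dictated by the types;
\item a certificate of smoothness. The Jacobian criterion gives boundedly many polynomials $\Delta_i(T)$ whose common zeros lie exactly below the singular points. The certificate is a solution of $\sum u_i\Delta_i\equiv1$ modulo $f_1$, together with the analogous solution at $\infty$.
\end{itemize}
For each congruence, we include the quotient among the variables. The certificates form an affine space of constant dimension. Then $V$ is defined by $O(n')$ equations of bounded degree in $O(n')$ variables.

By Katz \cite[Theorem~12]{Kat}, the compactly supported Betti numbers of an Artin--Schreier sheaf on $\A^k$ given by a polynomial of degree $D$ add up to at most $3(D+2)^k$. Applying this to $\sum y_iP_i$, where the $P_i$ are the equations of $V$, shows that $\dim H_c^*(V,\Ql)\leq C^{n'}$.

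Geometric connectedness and the types at the branch points are locally constant on $V$. For the types, note that branch points do not collide, and that the fixed scheme of each non-trivial element of $G$ is a relative Cartier divisor. The stabilizer of a point acts transitively on the ramification points specializing to it, and each of its elements fixes one of them. By Jordan's theorem there is only one. The stabilizer, its lower ramification filtration and its tame character are thus constant.

The locus with the required properties is therefore open and closed in $V$. Apply the trace formula to it, and divide by the number of certificates and by $|\operatorname{Aut}\mathcal E|$. Up to a power of $q^r$, the ratio $|\mathrm{GL}_{|G|}(\F_{q^r})|/|\operatorname{Aut}\mathcal E|$ is one of finitely many integer polynomials in $q^r$. The claim follows.
\end{proof}

\begin{corollary}[Approximate recurrence]\label{cor:recurrence}
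Let $s=1$ if we count regular extensions, and $s=|\Lambda|$ otherwise. The coefficient of $X^n$ in $(1-X^M)^s\sum_kR(k)(X/q^{d(\tau)})^k$ has absolute value at most
\[
C^{n+\|S\|}\,q^{d_S+C-cn},
\]
where $c,C>0$ depend only on $G$ and $\tau$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:local}, there are $\ll q^{rd_S}$ local data over $\F_{q^r}$ with the prescribed types. By Corollary~\ref{cor:largeq}, the coefficient over $\F_{q^r}$ is $O(q^{r(d_S+C-cn)})$ as $r\to\infty$ in our arithmetic progression, say $r\equiv1\pmod o$. Multiply by $|\mathrm{GL}_{|G|}(\F_{q^r})|$, write the result as $\sum\pm\alpha^r$ by Lemma~\ref{lem:betti}, and group the terms according to $\alpha^o$. Each group with $|\alpha|>q^{|G|^2+d_S+C-cn}$ must vanish on the whole progression. Taking $r=1$ and bounding the other terms individually proves the claim.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G\neq1$ be a finite group with $p\nmid|[G,G]|$, and let $\inv$ be an invariant. There are $q_0$, $\delta>0$ and $L\geq1$ such that the following hold for all powers $q\geq q_0$ of $p$.
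\begin{enumalpha}
\item The series $F$, $F^{\mathrm{field}}$ and $F^\reg$ continue meromorphically to a neighborhood of the disc $|X|\leq q^{-a+\delta}$. All their poles there satisfy $(q^aX)^L=1$.
\item These poles of $F^\reg$ have order at most $b$, and $X=q^{-a}$ is a pole of order exactly $b$.
\end{enumalpha}
\end{theorem}
Theorem~\ref{thm:intro} follows by subtracting the principal parts and applying Cauchy's estimate.
\begin{proof}
(a) Let $\tau_1,\dots,\tau_b$ represent the orbits of dominant types, and choose one $M$ for all of them. For $\mathbf n\in\Z_{\geq0}^b$ and $h\geq0$, consider the regular $\varphi$ whose finite places of type $\tau_i$ have total degree $n_i$, and whose remaining places contribute $h$ to the invariant. Let $\nu(\mathbf n,h)$ be their number divided by $q^{\sum d(\tau_i)n_i}$. Put $|\mathbf n|=\sum n_i$ and $Y_i=(q^aX)^{h(\tau_i)}$. Then
\[
F^\reg(X)=\sum_{\mathbf n,h}\nu(\mathbf n,h)\,Y_1^{n_1}\cdots Y_b^{n_b}X^h.
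\]
Fix $i$, and let $S$ consist of $\infty$ and all ramified places of types other than $\tau_i$. We have $\|S\|=O(|\mathbf n|+h+1)$. There are at most $q^k$ finite places of degree $k$, and polynomially many types with a given value of $h(\tau)$. By Lemma~\ref{lem:dominant}, the sum of $q^{d_S}$ over all choices of $S$ and its types is therefore at most $C^{|\mathbf n|+h+1}q^{a'h+\sum_{j\neq i}d(\tau_j)n_j}$. Corollary~\ref{cor:recurrence} gives
\begin{equation}\label{eq:step}
|\nu(\mathbf n,h)-\nu(\mathbf n-M\mathbf e_i,h)|\leq C^{|\mathbf n|+h+1}\,q^{a'h+C-cn_i},
\end{equation}
where $\nu=0$ if a coordinate is negative. Choosing $i$ with $n_i\geq|\mathbf n|/b$, we see that the coefficient indexed by $(\mathbf n,h)$ in
\[
\Phi(X):=F^\reg(X)\prod_{i=1}^b(1-Y_i^M)
\]
is at most $2^bC^{|\mathbf n|+h+1}q^{a'h+C-c|\mathbf n|/b}$. Since $a'<a$, this series converges absolutely for $|X|\leq q^{-a+2\delta}$ if $\delta$ is small and $q$ is large. This proves (a) for $F^\reg$, and the upper bound in (b).

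The same argument, with the factors $(1-Y_i^M)^s$, applies to $F$. The series $F^{\mathrm{field}}$ is a linear combination of the series $F$ for the subgroups of $G$, whose exponents are at most $a$.

(b) It remains to show that $\Phi(q^{-a})\neq0$. By telescoping,
\[
\Phi(q^{-a})=\sum_{h\geq0}q^{-ah}\lim_{k\to\infty}\ \sum_{\mathbf n\in(k-M,k]^b}\nu(\mathbf n,h).
\]
All terms are non-negative, so we need one positive limit.

By Harbater \cite{Har}, there is a regular $G$-cover of $\PP^1$ over $\F_p((z))$. It spreads out over a geometrically irreducible variety over $\F_p$. For large $q$, the Lang--Weil estimate thus provides a regular $\varphi_0$ with bounded invariant. By Chebotarev's theorem, every conjugacy class of $G$ is the Frobenius class of $\varphi_0$ at some place of degree one. Choose one such place for each class. Any $\varphi$ with the same localizations there is surjective by Jordan's theorem, and regular because a rational place splits completely.

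Let $k$ be a fixed multiple of $M$. Suppose that $\varphi_{i-1}$ has been constructed. Take as local data its localizations at $\infty$, at its ramified places, and at the chosen places, and consider $\cH_k$ for the type $\tau_i$. For large $q$, the Weil bound for the curve of labels gives a place $v\notin S$ of degree at most $|\Lambda|$ with $\fix_v(\varphi_{i-1})>0$. Then $\varphi_{i-1}$ and such a label define an $\F_q$-point of $\cH_k$ above $(\frac{k}{\deg v}v,0)$. Since $\cH_k$ is smooth, the component through this point is geometrically irreducible. By Lemma~\ref{lem:moduli}(c) and Lang--Weil, it has $\gg_kq^{\dim\cT_k}$ rational points. For all but a proportion $O_k(1/q)$ of them, $D$ is reduced and the characters $\chi_w$ are exact. Each resulting homomorphism comes from $O_k(q^{\dim\cT_k-d(\tau_i)k})$ points, by Lemma~\ref{lem:local}. We obtain $\gg_kq^{d(\tau_i)k}$ regular homomorphisms $\varphi_i$ that agree locally with $\varphi_{i-1}$ on $S$ and have new ramified places of type $\tau_i$ and total degree $k$. Each $\varphi_i$ arises from $O_k(1)$ choices of $\varphi_{i-1}$.

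After $b$ steps, we find $\nu(\mathbf n,h)\gg_k1$ for a pair with $n_i=k+O(1)$ and $h=O(1)$, where the last two bounds are independent of $k$ and $q$. Now increase the coordinates of $\mathbf n$ in steps of $M$, always raising a smallest one. By \eqref{eq:step}, the total change of $\nu$ is $O_k(q^{O(1)-ck})$ for large $q$. Choosing first $k$ and then $q$ large enough, we conclude that the limit for this $h$ is positive.
\end{proof}

\begin{example}\label{ex:disc}
Let $G$ be dihedral of order $2l$, with $l$ an odd prime, and count extensions of degree $l$ by discriminant in characteristic $2$. The only dominant type is a reflection group with jump $1$, for which $(d,h)=(2,l-1)$. Hence, $a=2/(l-1)$ and $b=1$.

For quartic $A_4$-extensions in characteristic $3$, there are three dominant types: a double transposition, and $C_3$ with jump $1$ or $2$. They have $(d,h)=(1,2)$, $(2,4)$ and $(3,6)$. For large $q$, the number of regular extensions with discriminant of degree at most $n$ thus has order of magnitude $n^2q^{n/2}$.
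\end{example}

\begin{example}\label{ex:asc}
Let each ramified place contribute $\max(1,\lastjump_v(\varphi))\deg v$. This is the invariant with $\omega=1$ on non-trivial groups, and with $\omega_0$ the indicator function of the non-trivial subgroups of $N$. For $G=P$, it is the degree of the Artin--Schreier conductor. Let $E$ be the $p$-torsion of a Sylow $p$-subgroup of $G$, and assume $E\neq1$. The dominant types have $A_1=E$, $A_2=1$ and arbitrary $g\in C_N(E)$. Hence,
\[
a=1+\dim_{\F_p}E,
\]
and $b$ is the number of orbits on $C_N(E)$ under conjugation by $C_G(E)$ and the map $g\mapsto g^q$. For $N=1$, these are the exponents found in \cite{Gun}.
\end{example}

\end{document}
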